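\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\va}{\varepsilon}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\jx}{\langle\xi\rangle}
\def\pf{\noindent{\bf Proof.\quad}}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1}. {\it #2}}

\begin{document}

\title{Singular sets and bubble decomposition for the heat flow of biharmonic maps in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}
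\maketitle

\begin{abstract}
We determine the possible singular sets of the heat flow of extrinsic biharmonic maps on a closed four-manifold at its first singular time. They are exactly the nonempty compact sets with finitely many connected components. In particular the singular set need not be finite, and it can be the whole manifold. On the flat torus we also prove, for every closed target, that the flow decomposes into a body map and finitely many bubbles along a subsequence of every sequence of times tending to a finite singular time or to infinity.
\end{abstract}

\section{Introduction}

Wang and Zheng \cite{WZ} proved an energy identity for approximate biharmonic maps in dimension four and applied it to the heat flow. Along one well chosen sequence of times tending to infinity, hessian energy is lost only at finitely many points, and the loss is the energy of finitely many bubbles. Here we ask what remains of this picture at a finite singular time, and along arbitrary sequences of times. We show that the energy identity persists, while the finiteness of the set of blow-up points fails.

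Let $(M,g)$ be a compact Riemannian $4$-manifold and $N\subset\R^d$ a closed smooth submanifold. Write $\PP(y)$ for the orthogonal projection onto $T_yN$, and $H=\partial_t+\Delta^2$. The heat flow of (extrinsic) biharmonic maps is the gradient flow of the hessian energy $E(u)=\int_M|\Delta u|^2$, namely
\begin{equation}\label{flow}
\partial_tu+\PP(u)\Delta^2u=0,\qquad\hbox{or equivalently}\qquad Hu\perp T_uN .
\end{equation}
If $\partial M\ne\emptyset$, then $u$ and $\partial_\nu u$ are kept fixed on $\partial M$. Time independent solutions are called biharmonic maps. Smooth solutions satisfy
\begin{equation}\label{diss}
E(u(s))-E(u(t))=2\int_s^t\!\!\int_M|\partial_tu|^2 .
\end{equation}

\begin{definition}
Let $u:M\times[0,T)\to N$ be a smooth solution of (\ref{flow}) with $T<\infty$. Its singular set $\Sing(u)$ consists of the points of $M$ having no neighborhood $U$ such that $u$ extends smoothly to $U\times[0,T]$. A bubble is a nonconstant smooth biharmonic map $\omega:\R^4\to N$ with $\int_{\R^4}(|\nabla^2\omega|^2+|\nabla\omega|^4)<\infty$.
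\end{definition}

We recall what is known. Lamm \cite{Lamm} proved global regularity for small initial energy. For arbitrary data, Gastel \cite{Gastel} and Wang \cite{W4} constructed global weak solutions with finitely many singular times, and Huang, Liu, Luo and Wang \cite{HLLW} did so on manifolds with boundary. Liu and Yin \cite{LY} showed that finite time singularities occur. Moser \cite{Moser} studied the first singular time of the intrinsic flow. For the harmonic map flow on surfaces, Struwe \cite{Struwe} proved that there are only finitely many singular {\it points}. Whether this holds for (\ref{flow}) was left open in \cite[Remark 1.2]{W4}, and the problem is stated again in the introduction of \cite{HLLW}.

Our first result answers this question in the negative and identifies all singular sets.

\begin{theorem}\label{main1}
Let $(M,g)$ be a closed Riemannian $4$-manifold. A nonempty set $K\subset M$ is the singular set of a smooth solution of (\ref{flow}) into some closed manifold $N$ if and only if $K$ is compact and has finitely many connected components.
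\end{theorem}

Thus on a connected $M$ a single bubble can make every point singular at the same time. The necessity of the condition is elementary. Sufficiency follows from the next theorem, which also covers bounded smooth domains in $\R^4$. The targets are small perturbations of a product of round spheres. For a smooth map $F:\Sp^{36}\to\R^5$ with $|F|<\frac12$, put
\begin{equation}\label{NF}
N_F=\Big\{\big((1-2F(y)\cdot z)^{1/2}\,y,\ z\big):\ y\in\Sp^{36},\ z\in\Sp^4\Big\}\subset\R^{42}.
\end{equation}

\begin{theorem}\label{main2}
Let $(M,g)$ be a compact Riemannian $4$-manifold, with or without boundary. Let $K$ be a compact subset of its interior with components $K_1,\dots,K_L$, where $1\le L<\infty$. Then there exist $F$, as close to $0$ in $C^\infty$ as we wish, $T\in(0,\infty)$, and a smooth solution $u:M\times[0,T)\to N_F$ of (\ref{flow}) such that\\
(i) $\Sing(u)=K$;\\
(ii) as $t\uparrow T$, $u(t)$ converges weakly in $W^{2,2}$ to a smooth map $u(T)$;\\
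(iii) there are smooth paths $a_i:[0,T)\to M$, whose sets of accumulation points as $t\uparrow T$ are the $K_i$, such that
$$
|\Delta u(t)|^2dv_g-|\Delta u(T)|^2dv_g-64\pi^2\sum_{i=1}^L\delta_{a_i(t)}\rightharpoonup0\qquad\hbox{as }t\uparrow T.
$$
\end{theorem}

The bubbles in these examples have scale $e^{-1/(T-t)}$. The map $F$ is not real analytic, and we do not know whether the singular set is finite for analytic targets, or for round spheres.

Our last result shows that the energy is accounted for by bubbles however they move. The elliptic energy identity of \cite{WZ} and Laurain--Rivi\`ere \cite{LR} (see also \cite{HM}) concerns flat domains, so we work on $\T^4=\R^4/(2\pi\mathbb Z)^4$. Fix $\chi_0\in C_0^\infty(B_1)$ equal to $1$ near $0$.

\begin{theorem}\label{main3}
Let $N$ be any closed manifold, $0<T\le\infty$, and $u:\T^4\times[0,T)\to N$ a smooth solution of (\ref{flow}). Every sequence $t_n\uparrow T$ has a subsequence for which there exist $u_*\in W^{2,2}(\T^4,N)$, bubbles $\omega_1,\dots,\omega_J$ with $J\ge0$, points $a_{j,n}$, and scales $\lambda_{j,n}\to0$ such that
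\begin{equation}\label{orth}
\frac{\lambda_{i,n}}{\lambda_{j,n}}+\frac{\lambda_{j,n}}{\lambda_{i,n}}+\frac{|a_{i,n}-a_{j,n}|}{\lambda_{j,n}}\to\infty\qquad(i\neq j)
\end{equation}
and
\begin{equation}\label{decomp}
\Big\|u(t_n)-u_*-\sum_{j=1}^J\omega_{j,n}\Big\|_{W^{2,2}}\to0,
\end{equation}
where $\omega_{j,n}(x)=\chi_0(x-a_{j,n})\big(\omega_j(\frac{x-a_{j,n}}{\lambda_{j,n}})-\omega_j(\infty)\big)$. In particular,
\begin{equation}\label{identity}
\lim_{t\uparrow T}E(u(t))=E(u_*)+\sum_{j=1}^JE(\omega_j).
\end{equation}
If $T<\infty$, then $u_*=\lim_{t\uparrow T}u(t)$ in $L^2$ and $\lambda_{j,n}^4=o(T-t_n)$. If $T=\infty$, then $u_*$ is a smooth biharmonic map.
\end{theorem}

Since the solutions of \cite{Gastel,W4} are smooth between their singular times, this applies at each singular time and at infinity. The results of \cite{WZ,LR} for the flow concern $T=\infty$ and one sequence of times. A decomposition along every sequence was proved for the harmonic map flow from $\R^2$ to $\Sp^2$ by Jendrej, Lawrie and Schlag \cite{JLS}.

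We outline the proofs. Moving a bubble of scale $\lambda$ at unit speed dissipates energy at a rate of about $\lambda^2|\log\lambda|$, whereas for harmonic maps on surfaces the rate is independent of $\lambda$. So (\ref{diss}) does not stop a small bubble from travelling far. To prove Theorem \ref{main2}, we first steer a bubble in $\Sp^4$ along a given path by an external force which is smooth up to the blow-up time. We then add a second component that embeds space-time into a sphere. This turns the force into a function on the target, and it can be produced by bending the target. Choosing the equation after the solution is an idea used by Tao \cite{Tao} for wave systems. Topping \cite{Topping} built special targets to make the harmonic map flow wind, and metrics were perturbed to prescribe singular sets of other problems in \cite{Simon2,JLY,Tsiamis}.

The argument of \cite{JLS} uses a local energy inequality and the fact that bubble energies are multiples of $4\pi$. Neither is available for Theorem \ref{main3}. We localize the energy in frequency instead of space, and we use Sard's theorem to show that the sums of bubble energies form a null set.

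In \S2 we collect facts about bubbles and bound the number of components of the singular set. In \S3 we solve the forced equation. In \S4 we remove the force and prove Theorems \ref{main1} and \ref{main2}. Theorem \ref{main3} is proved in \S5.

\section{Bubbles and the components of the singular set}

Let $p=(0,0,0,0,1)$, $\jx=(1+|\xi|^2)^{1/2}$ and $\mu=2\jx^{-2}$. Let
$$\sigma(\xi)=\jx^{-2}(2\xi,|\xi|^2-1)$$
be the inverse stereographic projection from $\R^4$ to $\Sp^4\setminus\{p\}$. The Paneitz operator $\cP=\Delta_{\Sp^4}^2-2\Delta_{\Sp^4}$ acts on spherical harmonics of degree $l$ as $l(l+1)(l+2)(l+3)$, and
\begin{equation}\label{paneitz}
\Delta^2(\phi\circ\sigma)=\mu^4\,(\cP\phi)\circ\sigma .
\end{equation}
In particular $\Delta^2\sigma=24\mu^4\sigma$. Hence $\sigma$ is a bubble in $\Sp^4$, with energy $24|\Sp^4|=64\pi^2$.

We use two known facts. First, there is $\va_0=\va_0(N)>0$ such that every bubble has $E(\omega)\ge\va_0$; see \cite[\S2]{HLLW}. Second, every bubble is of the form $\hat\omega\circ\sigma$ with $\hat\omega:\Sp^4\to N$ smooth. Indeed, $\omega(\xi/|\xi|^2)$ is in $W^{2,2}(B_1)$ by Hardy's inequality, and is biharmonic off the origin by conformal invariance. A point has zero capacity, so this map is weakly biharmonic, and such maps are smooth in dimension four \cite{W2}. Consequently
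\begin{equation}\label{decay}
|\partial^\alpha(\omega-\omega(\infty))|\le C_\alpha\jx^{-1-|\alpha|},\qquad E(\omega)=\int_{\R^4}|\nabla^2\omega|^2=\int_{\Sp^4}\hat\omega\cdot\cP\hat\omega .
\end{equation}

Let $\Sigma\subset[0,\infty)$ be the set of all finite sums of energies of bubbles in $N$, including $0$.

\begin{lemma}\label{sard}
$\Sigma$ has Lebesgue measure zero.
\end{lemma}
\pf Let $\mathcal B$ be the set of smooth critical points of $\hat E(\hat\omega)=\int\hat\omega\cdot\cP\hat\omega$ among maps from $\Sp^4$ to $N$. We make a Lyapunov--Schmidt reduction as in \cite{Simon1}. Fix $\gamma\in(0,1)$. Near $\hat\omega_0\in\mathcal B$, parametrize maps by $\hat\omega_v=\pi_N(\hat\omega_0+v)$, where $v\in C^{4,\gamma}(\hat\omega_0^*TN)$ and $\pi_N$ is the nearest point projection. The map
$$\mathcal M(v)=\PP(\hat\omega_0)\PP(\hat\omega_v)\cP\hat\omega_v\in C^{0,\gamma}(\hat\omega_0^*TN)$$
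is $C^\infty$. Its differential at $0$ is elliptic, so it is Fredholm. Let $W$ be a finite dimensional complement of the range. By the implicit function theorem, $Y=\mathcal M^{-1}(W)$ is near $0$ a finite dimensional $C^\infty$ manifold. It contains all nearby elements of $\mathcal B$, and these are critical points of the smooth function $\hat E|_Y$.

Since $\mathcal B\subset C^\infty$ is separable, countably many such manifolds $Y_i$ cover it. A sum of $k$ bubble energies is then a critical value of the smooth function $\hat E\oplus\dots\oplus\hat E$ on some product $Y_{i_1}\times\dots\times Y_{i_k}$. There are countably many products, and Sard's theorem applies to each. \qed

\begin{proposition}\label{components}
Let $M$ be closed and let $u:M\times[0,T)\to N$ be a smooth solution with $T<\infty$. Then $\Sing(u)$ is compact and has at most $E(u(0))/\va_0$ components.
\end{proposition}
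\pf Compactness is clear from the definition. By (\ref{diss}), $u(t)$ is bounded in $W^{2,2}\subset W^{1,4}$. Put $m=\sum_{l=1}^4|\nabla^lu|^{1/l}$. The equation expresses $Hu$ through spatial derivatives of order at most three. So, by parabolic estimates, a bound on $m$ in a backward cylinder bounds all derivatives in a smaller one.

Let $x_0\in\Sing(u)$. There are $(x_n,t_n)\to(x_0,T)$ with $\lambda_n^{-1}:=m(x_n,t_n)\ge n^2$. We may assume that $m\le2\lambda_n^{-1}$ on $B_{n\lambda_n}(x_n)\times[t_n-n^4\lambda_n^4,t_n]$. Otherwise move to a point where this fails and repeat; the process stops, and it moves the point a parabolic distance at most $2/n$. A subsequence of the parabolic rescalings of $u$ by $\lambda_n$ about $(x_n,t_n)$ converges smoothly to a nonconstant solution on $\R^4\times(-\infty,0]$. The integral of $|\partial_tu|^2$ is scale invariant and finite, so the limit is time independent. It is therefore a bubble. Hence
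\begin{equation}\label{conc}
\limsup_{t\uparrow T}\int_U|\Delta u(t)|^2\ge\va_0\qquad\hbox{for every neighborhood $U$ of $x_0$.}
\end{equation}

Suppose $\Sing(u)$ has at least $L$ components. Then it is a union of $L$ disjoint nonempty compact sets. Choose cut-off functions $\phi_1,\dots,\phi_L$ with disjoint supports, each equal to $1$ near one of these sets. We have
$$
\frac{d}{dt}\int\phi_i|\Delta u|^2=-2\int\phi_i|\partial_tu|^2+2\int(2\nabla\phi_i\cdot\nabla\Delta u+\Delta\phi_i\,\Delta u)\cdot\partial_tu .
$$
The right side is integrable on $[0,T)$, because $\nabla\phi_i$ is supported away from $\Sing(u)$. So $\int\phi_i|\Delta u(t)|^2$ has a limit as $t\uparrow T$, which is at least $\va_0$ by (\ref{conc}). Summing over $i$ gives $L\va_0\le E(u(0))$. \qed

\section{Moving a bubble by a smooth force}

In this section and the next, the blow-up time is $t=0$. Let $M$ and $K$ be as in Theorem \ref{main2}. For $z\in\Sp^4$ write $P(z)=I-zz^T$. The symbol $d$ denotes the differential in space and time.

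\begin{proposition}\label{forced}
There exist $t_1<0$, a compact set $K'$ in the interior of $M$, smooth paths $a_i:[t_1,0)\to K'$ with accumulation sets $K_i$, and a smooth map $Z:M\times[t_1,0)\to\Sp^4$, equal to $p$ outside $K'$, such that\\
(i) $f=P(Z)HZ$ and the one-form $q=Z\cdot df$, extended by zero for $t\ge0$, are smooth on $M\times[t_1,\infty)$;\\
(ii) as $t\uparrow0$, $Z-p$ and all its derivatives tend to $0$ locally uniformly on $M\setminus K$, while $|\nabla Z|(a_i(t),t)\to\infty$;\\
(iii) as $t\uparrow0$, $Z(t)\to p$ in $L^2$ and $|\Delta Z(t)|^2dv_g-64\pi^2\sum_i\delta_{a_i(t)}\rightharpoonup0$.
\end{proposition}

The proof rests on solving the linearized equation at $\sigma$ in spaces of growing functions. For $v:\R^4\to\R^5$ with $v\cdot\sigma=0$, the linearization of $P(Z)\Delta^2Z$ at $\sigma$ is
$$\cJ v=P(\sigma)\Delta^2v-24\mu^4v .$$
Let $W^s_\beta$ be the space on $\R^4$ with norm
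$$\|v\|_{W^s_\beta}^2=\sum_{|\alpha|\le s}\int_{\R^4}\jx^{2|\alpha|-2\beta-4}|\partial^\alpha v|^2 .$$
For $\beta\notin\mathbb Z$, the operator $\Delta:W^{s+2}_\beta\to W^s_{\beta-2}$ is Fredholm \cite{McOwen}. We also use the weighted Rellich, Sobolev and elliptic estimates, which follow from the usual ones by scaling on dyadic annuli; see \cite[\S1]{Bartnik}.

\begin{lemma}\label{linear}
Let $\beta\in\{\frac32,\frac52,\frac72,\dots\}$. Consider the maps $h\in\bigcap_sW^s_{\beta-4}$ with $h\cdot\sigma=0$ which, in case $\beta=\frac32$, also satisfy $\int h\cdot\partial_i\sigma=0$ for $1\le i\le4$. There is a linear operator $G$ on this space such that $v=Gh$ satisfies
$$
v\cdot\sigma=0,\qquad \cJ v=h,\qquad|\partial^\alpha v|\le C_\alpha\|h\|_{W^{|\alpha|}_{\beta-4}}\jx^{\beta-|\alpha|}.
$$
\end{lemma}
\pf Extend $\cJ$ to all $\R^5$-valued maps by $\tilde\cJ V=\cJ(P(\sigma)V)+\sigma\Delta^2(\sigma\cdot V)$. This operator is formally self-adjoint. By (\ref{decay}),
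$$\tilde\cJ=\Delta^2+\sum_{|\alpha|\le3}b_\alpha\partial^\alpha,\qquad \partial^{\alpha'}b_\alpha=O(\jx^{|\alpha|-5-|\alpha'|}).$$
So $\tilde\cJ:W^4_\beta\to W^0_{\beta-4}$ is a compact perturbation of $\Delta^2$, and is Fredholm. The annihilator of its range consists of the solutions $V\in W^0_{-\beta}$ of $\tilde\cJ V=0$.

Let $V$ be such a solution. Elliptic estimates give $\partial^\alpha V=O(\jx^{-\beta-|\alpha|})$. The function $\sigma\cdot V$ is biharmonic and decays, so it vanishes. Thus $V=\hat V\circ\sigma$ for a tangent vector field $\hat V$ on $\Sp^4\setminus\{p\}$. By the decay and (\ref{paneitz}), $\hat V$ belongs to $W^{2,2}(\Sp^4,\R^5)$ and is a weak solution on $\Sp^4$ of
\begin{equation}\label{jacobi}
P(z)\cP\hat V=24\hat V .
\end{equation}
For $b\in\R^5$ let $V_b(z)=b-(b\cdot z)z$. The components of $(b\cdot z)z-b/5$ are spherical harmonics of degree two. Hence $V_b$ has mean $4b/5$, and $\cP V_b=24b-120(b\cdot z)z$, so that $V_b$ solves (\ref{jacobi}).

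Choose $b$ so that $W=\hat V-V_b$ has mean zero. Testing (\ref{jacobi}) gives $\langle\cP W,W\rangle=24\|W\|_{L^2}^2$. Since $24$ is the first positive eigenvalue of $\cP$, we get $W(z)=Az$ for a matrix $A$, which is skew because $W$ is tangent. Thus $\hat V$ is a conformal Killing field. It follows that $V=Y\cdot\nabla\sigma$, where $Y$ is a conformal Killing field of $\R^4$ and hence a polynomial. As $|V|=\mu|Y|$, the decay of $V$ forces $Y$ to be constant if $\beta=\frac32$, and zero if $\beta\ge\frac52$.

Every $h$ as in the statement therefore lies in the range of $\tilde\cJ$. Let $G$ be a bounded right inverse on this range, followed by $P(\sigma)$. Elliptic estimates give $\|Gh\|_{W^{s+4}_\beta}\le C\|h\|_{W^s_{\beta-4}}$, and Sobolev's inequality gives the pointwise bound. \qed

\noindent{\bf Proof of Proposition \ref{forced}}. It suffices to treat a connected $K$. The map constructed below equals $p$ outside an arbitrarily small neighborhood of $K$ for $t$ near $0$, so the maps for different components can be glued.

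\step{1}{The path.} Call a smooth function on $[-1,0)$ {\it moderate} if each of its derivatives, of order $j\ge0$, is $O(|t|^{-m})$ for some $m$ depending on $j$. For paths this refers to an embedding of $M$ in a Euclidean space.

Fix $x_0\in K$. For large $n$ take a maximal $2^{-n}$-separated subset of $K$ containing $x_0$; it has at most $C2^{4n}$ points. Join two of them if their distance is at most $3\cdot2^{-n}$. This graph is connected because $K$ is. So it has a closed walk from $x_0$ through all vertices with at most $C2^{4n}$ edges. During $[-2^{-n},-2^{-n-1}]$, let $a(t)$ follow the corresponding geodesic segments. Spend equal time on each, using a fixed smooth parametrization which is constant near its ends. Put $a=x_0$ for earlier times. Then $|a^{(j)}(t)|\le C_j|t|^{-5j}$, and the accumulation set of $a$ is $K$.

Let $e_1(t),\dots,e_4(t)$ be a parallel orthonormal frame along $a$. It is moderate as well. For a small $r\le\frac14$ we use the coordinates $(y,t)\in B_{2r}\times[-1,0)$ given by $x=\exp_{a(t)}(y^ie_i(t))$. Set
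$$\lambda(t)=e^{1/t},\qquad \xi=y/\lambda,\qquad\rho=(|y|^2+\lambda^2)^{1/2}=\lambda\jx\le1,\qquad\sigma_\lambda(y,t)=\sigma(y/\lambda).$$
Fix a radial $\chi\in C_0^\infty(B_{2r})$ with $0\le\chi\le1$ and $\chi=1$ on $B_r$.

\step{2}{Function classes.} Let $\cO^\beta$ be the class of smooth functions on $B_{2r}\times[-1,0)$ such that
$$|\partial_t^j\partial_y^\alpha v|\le C_{j,\alpha,\va}\,\lambda^{-\va}\rho^{\beta-|\alpha|}\qquad\hbox{for all $j$, $\alpha$ and all $\va>0$.}$$
Put $\cS^\beta=\lambda^{1/2}\cO^\beta$ and $\cS^\infty=\bigcap_\beta\cS^\beta$. These classes decrease as $\beta$ increases. They are preserved by $\partial_t$, by $y\cdot\nabla_y$ and by moderate factors, while $\partial_y$ lowers $\beta$ by one. Since $\lambda'/\lambda$ is moderate, the definition is unchanged if $\partial_t$ is taken at fixed $\xi$. Moreover,
\begin{equation}\label{rules}
\cO^\beta\cO^\gamma\subset\cO^{\beta+\gamma},\qquad\cS^\beta\subset\cO^{\beta+1/2},\qquad\sigma_\lambda-p=\frac{(2\lambda y,-2\lambda^2)}{\rho^2}\in\cS^{-1/2}.
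\end{equation}
A function smooth near the compact closure of the range of an element of $\cO^0$ maps that element into $\cO^0$. An element of $\cS^\beta$ which vanishes for $|y|<r$, or for $t$ near $0$, belongs to $\cS^\infty$.

In our coordinates, the time derivative at fixed $x$ is $\partial_t+b^i(y,t)\partial_i$. All derivatives of $b^i$ and of $g_{ij}(y,t)$ are bounded by powers of $|t|^{-1}$, and $g_{ij}=\delta_{ij}+O(|y|^2)$. Taylor expansion of the coefficients in $y$ gives
$$H=\Delta_y^2+D_0+D_1,\qquad D_0=\sum_{2\le|\alpha|\le4}c_\alpha\partial_y^\alpha,\qquad D_1=\partial_t+\sum_{1\le|\alpha|\le4}c'_\alpha\partial_y^\alpha .$$
Here $c_\alpha$ is a homogeneous polynomial in $y$ of degree $|\alpha|-2$ with moderate coefficients, and $c'_\alpha\in\cO^{|\alpha|-1}$. So $D_0$ lowers $\beta$ by two and $D_1$ lowers it by one. Both annihilate constants.

\step{3}{The linear and the nonlinear estimate.} Let $\cJ_\lambda$ be $\lambda^{-4}\cJ$, acting in the variable $\xi$. It lowers $\beta$ by four. Call $v$ tangent if $v\cdot\sigma_\lambda=0$.

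\smallskip
\noindent(A) {\it Let $\beta\in\{\frac32,\frac52,\dots\}$ and let $h\in\cS^{\beta-4}$ be tangent. If $\beta=\frac32$, assume that $\int\chi h\cdot\partial_i\sigma_\lambda\,dy=0$ for all $i$ and $t$. Then there is a tangent $v\in\cS^\beta$ with $\cJ_\lambda v-h\in\cS^\infty$.}

\smallskip
Put $\tilde h(\xi,t)=\lambda^4(\chi h)(\lambda\xi,t)$. It is supported in $|\xi|\le2r/\lambda$ and satisfies
$$|\partial_t^j\partial_\xi^\alpha\tilde h|\le C\lambda^{\beta+1/2-\va}\jx^{\beta-4-|\alpha|}.$$
Integration costs a factor $|\log\lambda|^{1/2}$, so $\|\partial_t^j\tilde h\|_{W^s_{\beta-4}}\le C\lambda^{\beta+1/2-2\va}$. Define $v(\lambda\xi,t)=(G\tilde h(\cdot,t))(\xi)$. The operator $G$ does not depend on $t$, so Lemma \ref{linear} gives $v\in\cS^\beta$. Finally $\cJ_\lambda v-h=(\chi-1)h\in\cS^\infty$. This proves (A).

For a tangent $w\in\cS^{3/2}$, the map $\sigma_\lambda+w$ is bounded and has length at least $1$. Set
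$$Z_w=\frac{\sigma_\lambda+w}{|\sigma_\lambda+w|},\qquad\Phi(w)=P(Z_w)HZ_w .$$

\noindent(B) {\it If $w\in\cS^{3/2}$ and $v\in\cS^\beta$ are tangent and $\beta\ge\frac32$, then $\Phi(w+v)-\Phi(w)-\cJ_\lambda v\in\cS^{\beta-2}$.}

\smallskip
Both $Z_{w+v}-Z_w$ and $P(Z_{w+v})-P(Z_w)$ lie in $\cS^\beta$, and $Z_w\in\cO^0$. So the terms containing $D_0+D_1$ contribute an element of $\cS^{\beta-2}$. The remaining part $\Phi_0(w)=P(Z_w)\Delta_y^2Z_w$ is a sum of products of derivatives of $\sigma_\lambda+w$, of total order four, with coefficients smooth in $\sigma_\lambda+w$. Its differential at $0$ is $\cJ_\lambda$, and
$$\Phi_0(w+v)-\Phi_0(w)-\cJ_\lambda v=\int_0^1\!\!\int_0^1D^2\Phi_0\big(s'(w+sv)\big)[w+sv,v]\,ds'\,ds .$$
Each term of the integrand contains four derivatives, one factor coming from $w+sv\in\cS^{3/2}\subset\cO^2$, and one coming from $v$. So it lies in $\cS^{\beta+2-4}$, uniformly in $s,s'$. This proves (B).

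\step{4}{Solution to all orders.} We construct tangent maps $w_k\in\cS^{k+3/2}$ such that $W_k=w_0+\dots+w_k$ satisfies
\begin{equation}\label{induct}
\Phi(W_k)\in\cS^{k-3/2}.
\end{equation}
Since $\sigma$ is biharmonic, $\Phi(0)=P(\sigma_\lambda)D_0\sigma_\lambda+P(\sigma_\lambda)D_1\sigma_\lambda$. By (\ref{rules}) the two terms lie in $\cS^{-5/2}$ and $\cS^{-3/2}$ respectively. The operator $D_0$ commutes with $y\mapsto-y$, and $\sigma(-\xi)={\rm diag}(-1,-1,-1,-1,1)\,\sigma(\xi)$. Hence $D_0\sigma_\lambda\cdot\partial_i\sigma_\lambda$ is odd in $y$. So (A) applies with $\beta=\frac32$ to $h=-P(\sigma_\lambda)D_0\sigma_\lambda$, and yields $w_0$. By (B), (\ref{induct}) holds for $k=0$.

Given $W_k$, let $w_{k+1}$ come from (A) with $\beta=k+\frac52$ and $h=-P(\sigma_\lambda)\Phi(W_k)$. We have
$$\Phi(W_k)+h=\big(P(Z_{W_k})-P(\sigma_\lambda)\big)\Phi(W_k)\in\cS^{k+1/2}.$$
So (B) gives $\Phi(W_{k+1})\in\cS^{k+1/2}\subset\cS^{k-1/2}$, which completes the induction.

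Fix a smooth $\eta:\R\to[0,1]$ equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. Since $\lambda$ decays faster than any power of $|t|$, we can choose $\delta_k\downarrow0$ such that
$$\big|\partial_t^j\partial_y^\alpha\big(\eta(t/\delta_k)w_k\big)\big|\le2^{-k}\lambda^{\frac12-\frac1{k+1}}\rho^{k+\frac32-|\alpha|}\qquad\hbox{for }j+|\alpha|\le k .$$
The sum $w=\sum_k\eta(t/\delta_k)w_k$ is locally finite. It is tangent, and $w-W_k\in\cS^{k+5/2}$ for every $k$. By (B) and (\ref{induct}), $\Phi(w)\in\cS^{k-3/2}$ for every $k$. That is, $\Phi(w)\in\cS^\infty$.

\step{5}{Conclusion.} We have $Z_w-p\in\cS^{-1/2}$. So for $t$ near $0$ we may define
$$Z=\frac{p+\chi(Z_w-p)}{|p+\chi(Z_w-p)|},$$
extended by $p$ outside the coordinate ball. For $|y|<r$ we have $f=\Phi(w)$. For $|y|\ge r$, all derivatives of $Z-p$ are $O(\lambda^{1/2-\va})$. Hence $f\in\cS^\infty$. Since $Z\in\cO^0$, the components of $q$ lie in $\cS^\infty$ too. All derivatives of $f$ and $q$ in $(x,t)$ are therefore $O(\lambda^{1/4})$, which is (i). Statements (ii) and (iii) follow from $Z-p\in\cS^{-1/2}$, $Z-\sigma_\lambda\in\cS^{3/2}$ and $E(\sigma)=64\pi^2$. \qed

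\section{Absorbing the force into the target manifold}

Let $Z,f,q,K'$ be given by Proposition \ref{forced}. We look for a solution of (\ref{flow}) of the form $u=(X,Z)$, where $X$ takes values in $\Sp^{36}$ and is smooth across $t=0$.

\medskip
\noindent{\bf Proof of Theorem \ref{main2}}.

\step{1}{A solution that embeds space-time.} Choose an embedding $\psi:M\to(0,2\pi)^9$. For a large integer $m$ let
$$\phi=18^{-1/2}\big(e^{i\psi_j},e^{im\psi_j}\big)_{j=1}^9:\ M\to\Sp^{35}\subset\mathbb C^{18}.$$
This is an embedding, and $\phi\cdot\Delta^2\phi=\frac{m^4}{18}\sum_j|\nabla\psi_j|^4+O(m^3)>0$. Take an open set $U\supset K'$ with closure in the interior of $M$. Take a smooth $\theta:M\to[0,\frac\pi4]$ equal to $\frac\pi4$ near $\overline U$ and to $0$ near $\partial M$.

Let $X_0$ be the short time solution of (\ref{flow}) into $\Sp^{36}$ with initial value $(\sin\theta\,\phi,\cos\theta)$. The initial value is constant near $\partial M$, so $X_0$ is smooth on the closed cylinder. We translate time so that this cylinder is $Q=M\times[-\tau,\tau]$.

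The equation reads $HX_0=\kappa X_0$, with $\kappa=X_0\cdot\Delta^2X_0$. Near $\overline U$ at the initial time, $\kappa=\frac12\phi\cdot\Delta^2\phi>0$. There the last coordinate of $\partial_tX_0$ is $\kappa/\sqrt2\neq0$, while that of each spatial derivative is zero. So if $\tau$ is small, $X=X_0$ has the following properties:
\begin{equation}\label{clock}
\begin{array}{l}
\hbox{on $\overline U\times[-\tau,\tau]$, $dX$ is injective and $X\cdot\Delta^2X>0$;}\\[2pt]
\hbox{each point of $X(\overline U\times[-\tau,\tau])$ has exactly one preimage in $Q$.}
\end{array}
\end{equation}
They persist under small perturbations in $C^{4+\gamma,1+\gamma/4}(Q)$, where $\gamma\in(0,1)$ is fixed.

\step{2}{The reaction to the force.} For small $\delta>0$ put $f_\delta=\eta(t/\delta)f$ and $q_\delta=\eta(t/\delta)q$, with $\eta$ as in \S3. Both are supported in $\mathcal C=K'\times[-\tau/4,0]$. They tend to $0$ in $C^\infty(Q)$ as $\delta\to0$, because $f$ and $q$ vanish to infinite order at $t=0$.

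For $X:Q\to\R^{37}$ near $X_0$, let $Y_\delta(X)$ be the space-time vector field dual to $q_\delta$ in the metric $dX\cdot dX$. Let $V_\delta(X)=dX(Y_\delta(X))$. Both are zero off $\mathcal C$. Thus $V_\delta(X)$ is the vector in the image of $dX$ determined by
\begin{equation}\label{V}
V_\delta(X)\cdot dX=q_\delta .
\end{equation}
Let $\Lambda(X)=\frac12\Delta^2|X|^2-X\cdot\Delta^2X$, which involves derivatives of order at most three. We solve
\begin{equation}\label{Xeq}
HX+\Lambda(X)X=V_\delta(X)
\end{equation}
with the initial and boundary values of $X_0$. Note that $X_0$ solves (\ref{Xeq}) when the right side is zero.

Let $\mathcal X$ consist of the maps $w\in C^{4+\gamma,1+\gamma/4}(Q)$ with $w=\partial_tw=0$ at $t=-\tau$ and $w=\partial_\nu w=0$ on $\partial M$. Let $\mathcal Y$ consist of the maps in $C^{\gamma,\gamma/4}(Q)$ which vanish at $t=-\tau$. By parabolic Schauder theory \cite{Solonnikov}, the sum of $H$ and any operator of spatial order at most three with smooth coefficients is an isomorphism from $\mathcal X$ to $\mathcal Y$. The right side of (\ref{Xeq}) depends smoothly on $X\in X_0+\mathcal X$ near $X_0$, and linearly on $q_\delta$. So the implicit function theorem gives solutions $X_\delta$ with $X_\delta-X_0\to0$ in $\mathcal X$.

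Difference quotients of $X_\delta$ solve linear systems whose principal part is a small perturbation of $H$, and near $\partial M$ the system (\ref{Xeq}) is semilinear. Schauder estimates and induction show that $X_\delta$ is smooth on $Q'=M\times[-\tau/2,\tau/2]$, with bounds independent of $\delta$. Hence $X_\delta\to X_0$ in $C^\infty(Q')$.

The function $h=\frac12(|X_\delta|^2-1)$ belongs to $\mathcal X$, and (\ref{Xeq}) gives
$$Hh+2\Lambda(X_\delta)h-dh\big(Y_\delta(X_\delta)\big)=0 .$$
As $\delta\to0$, the operator on the left converges in norm to the isomorphism $H+2\Lambda(X_0)$. So $h=0$ for small $\delta$. Writing $X=X_\delta$ and $V=V_\delta(X_\delta)$, we have obtained
\begin{equation}\label{Xfinal}
|X|=1,\qquad HX=\kappa X+V,\qquad\kappa=X\cdot\Delta^2X,
\end{equation}
and $X$ satisfies (\ref{clock}).

\step{3}{The target.} By (\ref{clock}), $X$ embeds $\Omega=U\times(-\tau/2,\tau/2)$ in $\Sp^{36}$, and $X(\mathcal C)$ has positive distance from $X(Q'\setminus\Omega)$. So there is $s>0$, independent of small $\delta$, with the following two properties. The normal exponential map of $X(\Omega)$ in $\Sp^{36}$ is a diffeomorphism on the normal vectors $n$ with $|n|<2s$. The closed tube of radius $s$ over $\mathcal C$ meets $X(Q')$ only in $X(\mathcal C)$.

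Let $\zeta\in C_0^\infty([0,s))$ equal $1$ near $0$. Define
$$F\big(\exp_{X(x,t)}n\big)=\zeta(|n|)\,\frac{f_\delta(x,t)}{\kappa(x,t)}$$
on the tube, and $F=0$ elsewhere. Then $F:\Sp^{36}\to\R^5$ is smooth, and $F\to0$ in $C^\infty$ as $\delta\to0$. On $\Omega$ we have $F(X)=f_\delta/\kappa$, and the gradients $\nabla F_j(X)$ of the components lie in the image of $dX$. On $Q'\setminus\mathcal C$, both $F(X)$ and $\nabla F_j(X)$ vanish.

\step{4}{The equation.} Let $-\delta\le t<0$, so that $f_\delta=f$ and $q_\delta=q$. Extend $F$ to be homogeneous of degree zero. Then $N_F$ is defined by the equations
$$|y|^2+2F(y)\cdot z=1,\qquad|z|=1 .$$
Since $f\cdot Z=0$, we have $F(X)\cdot Z=0$. So $u=(X,Z)$ takes values in $N_F$. The normal space at $u$ is spanned by
$$\nu_1=\Big(X+\sum_jZ_j\nabla F_j(X),\ F(X)\Big),\qquad\nu_2=(0,Z).$$
On $\Omega$, using $f\cdot Z=0$ again and (\ref{V}),
$$\kappa\sum_jZ_j\nabla F_j(X)\cdot dX=\kappa\,Z\cdot d(f/\kappa)=Z\cdot df=q=V\cdot dX .$$
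The vectors $\kappa\sum_jZ_j\nabla F_j(X)$ and $V$ both lie in the image of $dX$, so they are equal. Off $\Omega$ both are zero. By (\ref{Xfinal}),
$$Hu=\big(\kappa X+V,\ f+(Z\cdot HZ)Z\big)=\kappa\,\nu_1+(Z\cdot HZ)\,\nu_2 .$$
Thus $u$ solves (\ref{flow}) in $N_F$ on $M\times[-\delta,0)$, and $u$ is constant with $\partial_\nu u=0$ on $\partial M$.

The component $X$ is smooth up to $t=0$. So Proposition \ref{forced}(ii) shows that $\Sing(u)=K$. The remaining assertions follow from Proposition \ref{forced}(iii), with limit map $(X(\cdot,0),p)$. A translation of time by $T=\delta$ finishes the proof. \qed

\noindent{\bf Proof of Theorem \ref{main1}}. Combine Proposition \ref{components} with Theorem \ref{main2}. \qed

\section{No hessian energy in the necks along any sequence of times}

For a smooth map $v$ into $N$, let $h(v)=\PP(v)\Delta^2v$ be its bi-tension field. We need the following case of \cite[Theorem 1.2]{WZ}; see also \cite{LR}.

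\begin{theorem}\label{elliptic}
Let $v_n:B_R\subset\R^4\to N$ be smooth, with $\int(|\nabla^2v_n|^2+|\nabla v_n|^4)$ bounded and $\|h(v_n)\|_{L^2}\to0$. Then a subsequence converges weakly in $W^{2,2}$ to a smooth biharmonic map $v$. The convergence is strong in $W^{2,2}_{\rm loc}\cap C^0_{\rm loc}$ away from finitely many points $x_i$, and
$$|\nabla^2v_n|^2dx\rightharpoonup|\nabla^2v|^2dx+\sum_im_i\delta_{x_i},\qquad m_i\in\Sigma\setminus\{0\}.$$
\end{theorem}

Since $m_i\ge\va_0$, the same holds on $\R^4$ for maps of bounded energy on expanding balls.

We also need a test inequality. With $\Pi=I-\PP(v)$ we have $\Pi\nabla v=0$, and so
$$\Delta^2v=h(v)-{\rm div}\big(\nabla(\nabla\Pi\cdot\nabla v)+2\nabla\Pi\,\Delta v\big)+\Delta\Pi\,\Delta v .$$
On a flat torus of any size, $\|\nabla^2w\|_{L^2}=\|\Delta w\|_{L^2}$ and $\|\nabla w\|_{L^4}^2\le C\|w\|_{L^\infty}\|\Delta w\|_{L^2}$. Hence, for smooth $w$,
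\begin{equation}\label{test}
\Big|\int\Delta v\cdot\Delta w\Big|\le\|h(v)\|_{L^2}\|w\|_{L^2}+C\Big(\|w\|_{L^\infty}+\|w\|_{L^\infty}^{1/2}\|\Delta w\|_{L^2}^{1/2}\Big),
\end{equation}
where $C$ depends only on $N$ and a bound for $E(v)$.

Now let $u$ and $t_n$ be as in Theorem \ref{main3}, and write $u_n=u(t_n)$. The maps $u_n$ need not have small bi-tension, but at each scale they are close to maps that do.

\begin{lemma}\label{compare}
Suppose that $r_n\to0$, or that $T=\infty$ and $r_n=1$. Then there are smooth maps $v_n:\T^4\to N$ such that
$$r_n^2\|h(v_n)\|_{L^2}+r_n^{-2}\|v_n-u_n\|_{L^2}+|E(v_n)-E(u_n)|\to0 .$$
\end{lemma}
\pf By (\ref{diss}), $\epsilon_n=\int_{t_n-r_n^4}^{t_n}\|\partial_tu\|_{L^2}^2\,dt\to0$. Choose $s_n\in[t_n-r_n^4,t_n]$ with $r_n^4\|\partial_tu(s_n)\|_{L^2}^2\le\epsilon_n$, and put $v_n=u(s_n)$. Then $h(v_n)=-\partial_tu(s_n)$, $\|v_n-u_n\|_{L^2}^2\le r_n^4\epsilon_n$ and $|E(v_n)-E(u_n)|\le2\epsilon_n$. \qed

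\noindent{\bf Proof of Theorem \ref{main3}}. We pass to subsequences without changing notation. Let $u_n\rightharpoonup u_*$ in $W^{2,2}$. If $T=\infty$, then $u_*$ is a smooth biharmonic map, by Lemma \ref{compare} with $r_n=1$ and Theorem \ref{elliptic}. If $T<\infty$, then $u(t)\to u_*$ in $L^2$ by (\ref{diss}), and
\begin{equation}\label{L2}
\|u_n-u_*\|_{L^2}^2=o(T-t_n).
\end{equation}

\step{1}{Extraction of the bubbles.} A {\it frame} is a sequence $(a_n,\lambda_n)$ with $a_n\in\T^4$ and $\lambda_n\to0$. Its {\it profile} is the weak $W^{2,2}_{\rm loc}$ limit of $u_n(a_n+\lambda_n\cdot)$, along a subsequence. Apply Lemma \ref{compare} with $r_n=\lambda_n$. The maps $v_n(a_n+\lambda_n\cdot)$ have the same limit, and their bi-tension fields tend to $0$ in $L^2$. So every profile is a constant or a bubble. If $T<\infty$ and $T-t_n=O(\lambda_n^4)$, then by (\ref{L2}) the profile is the limit of $u_*(a_n+\lambda_n\cdot)$, which is constant. This proves the assertion about the scales.

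Call frames orthogonal if they satisfy (\ref{orth}). Given $J$ mutually orthogonal frames whose profiles are bubbles $\omega_j$, put
$$R_n=u_n-u_*-\sum_{j=1}^J\omega_{j,n}.$$
Then $R_n\rightharpoonup0$ in $W^{2,2}$. By (\ref{decay}) and (\ref{orth}), the functions $\Delta u_*$ and $\Delta\omega_{j,n}$ are asymptotically orthogonal in $L^2$. Also $\int\Delta u_n\cdot\Delta\omega_{j,n}\to E(\omega_j)$, so $\Delta R_n$ is asymptotically orthogonal to all of them. Hence
\begin{equation}\label{pyth}
E(u_n)=E(u_*)+\sum_jE(\omega_j)+E(R_n)+o(1).
\end{equation}
In particular $J\le E(u(0))/\va_0$. Choose the subsequence and the frames so that $J$ is maximal. Then every frame orthogonal to the chosen ones has constant profile. Any other frame differs from a chosen one, along a subsequence, by a convergent translation and dilation. In both cases
\begin{equation}\label{vanish}
\lambda_n^2(\Delta R_n)(a_n+\lambda_n\cdot)\rightharpoonup0\quad\hbox{in }L^2_{\rm loc}(\R^4).
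\end{equation}
It remains to show that $E(R_n)\to0$, which gives (\ref{decomp}) and (\ref{identity}).

\step{2}{The remainder has no energy at any single scale.} For a function $\psi$ on $\R^4$, let $\psi(rD)$ be the Fourier multiplier with symbol $\psi(rk)$. We claim that
\begin{equation}\label{band}
\|\psi(r_nD)\Delta R_n\|_{L^2}\to0\qquad\hbox{for every real radial $\psi\in C_0^\infty(\R^4\setminus\{0\})$ and every $r_n\to0$.}
\end{equation}
Put $w_n=\psi(r_nD)^2R_n$. By Plancherel's theorem,
$$r_n^{-2}\|w_n\|_{L^2}+\|\Delta w_n\|_{L^2}+r_n^2\|\Delta^2w_n\|_{L^2}\le C .$$
For a fixed Schwartz function $\Gamma$ we have $w_n(x)=\int_{\R^4}\Gamma(y)\,r_n^2(\Delta R_n)(x+r_ny)\,dy$. The rescaled Laplacians are uniformly bounded in $L^2$ on unit balls. So (\ref{vanish}), applied at a maximum point of $|w_n|$, gives $\|w_n\|_{L^\infty}\to0$.

Take $v_n$ from Lemma \ref{compare} at the scale $r_n$. Then $\int\Delta v_n\cdot\Delta w_n\to0$ by (\ref{test}), and $\int(u_n-v_n)\cdot\Delta^2w_n\to0$ by the bound above. Next, $\int\Delta u_*\cdot\Delta w_n\to0$ because $\Delta w_n\rightharpoonup0$. Finally, $\int\Delta\omega_{j,n}\cdot\Delta w_n\to0$, because $\Delta^2\omega_{j,n}$ is bounded in $L^1$ by (\ref{decay}). Hence $\int\Delta R_n\cdot\Delta w_n\to0$, which is (\ref{band}).

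\step{3}{Choice of a scale.} Fix a smooth, radial, nonincreasing $\varphi$ equal to $1$ on $B_1$ and to $0$ outside $B_2$. The energy at scales below $r$ is
$$E_r(v)=\int_{\T^4}\Delta v\cdot(1-\varphi(rD))\Delta v .$$
It is continuous and nondecreasing in $r$. It tends to $0$ as $r\to0$, and equals $E(v)$ for $r\ge2$.

Suppose that $E(R_n)\to e>0$. We may assume that $E_{\lambda_{j,n}}(R_n)\to e_j$ for each $j$. By Lemma \ref{sard} there is $e_*\in(0,e)$, different from all $e_j$, such that
\begin{equation}\label{avoid}
e_*+\sum_{j\in A}E(\omega_j)\notin\Sigma\qquad\hbox{for every }A\subset\{1,\dots,J\}.
\end{equation}
Choose $r_n$ with $E_{r_n}(R_n)=e_*$. Since $R_n\rightharpoonup0$, we have $E_r(R_n)\to e$ for each fixed $r$. Therefore $r_n\to0$. If $r_n/\lambda_{j,n}$ stayed in a compact subset of $(0,\infty)$, then (\ref{band}) would give $e_*=e_j$. So we may assume that $\lambda_{j,n}/r_n\to0$ for $j$ in some set $A$, and $\lambda_{j,n}/r_n\to\infty$ for $j\notin A$.

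In $L^2$ we then have $\varphi(r_nD)\Delta\omega_{j,n}\to0$ for $j\in A$. The operator $1-\varphi(r_nD)$, applied to $\Delta u_*$ or to $\Delta\omega_{j,n}$ with $j\notin A$, gives a sequence tending to $0$. With the orthogonality in Step 1, this yields $E_{r_n}(u_n)\to e_*+\sum_{j\in A}E(\omega_j)$.

Take $v_n$ from Lemma \ref{compare} at the scale $r_n$. Then $E(v_n)-E(u_n)\to0$ and
$$\|\varphi(r_nD)\Delta(v_n-u_n)\|_{L^2}\le Cr_n^{-2}\|v_n-u_n\|_{L^2}\to0 .$$
Hence
\begin{equation}\label{limit}
E_{r_n}(v_n)\to e_*+\sum_{j\in A}E(\omega_j).
\end{equation}

\step{4}{The limit in (\ref{limit}) belongs to $\Sigma$.} Let $\tilde v_n(y)=v_n(r_ny)$ on the torus $\T_n=r_n^{-1}\T^4$. Put $g_n=\varphi(D)\tilde v_n$ and $w_n=\tilde v_n-g_n$. Then
$$\|h(\tilde v_n)\|_{L^2(\T_n)}\to0,\qquad\|w_n\|_{W^{2,2}(\T_n)}\le C,\qquad E_{r_n}(v_n)=\int_{\T_n}\Delta\tilde v_n\cdot\Delta w_n .$$
For any $y_n\in\T_n$, the frame $(r_ny_n,r_n)$ is orthogonal to the chosen ones. So, along a subsequence, $\tilde v_n(y_n+\cdot)$ converges weakly to a constant. Since $\varphi(D)$ is convolution with a Schwartz function of integral one, $g_n(y_n+\cdot)$ converges to the same constant in $C^\infty_{\rm loc}$. By Theorem \ref{elliptic}, the measures $|\nabla^2\tilde v_n(y_n+\cdot)|^2dy$ converge to a finite sum of point masses, with total mass in $\Sigma$.

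Choose a maximal family of sequences $y_{1,n},\dots,y_{I,n}$, with mutual distances tending to infinity, for which these total masses $m_1,\dots,m_I$ are positive. The family is finite because $m_i\ge\va_0$. Choose $R$ so that all the point masses lie in $B_R$.

Then $w_n\to0$ uniformly outside $\bigcup_iB_{R+1}(y_{i,n})$. Indeed, let $y_n$ be a sequence of points outside these balls. Along a subsequence, either it stays at bounded distance from some $y_{i,n}$, or by maximality it carries no mass. In both cases $\tilde v_n$ and $g_n$ converge uniformly near $y_n$ to the same constant.

Let $\zeta_n$ be cut-off functions, bounded in $C^2$, equal to $1$ on $\bigcup_iB_{R+1}(y_{i,n})$ and supported in $\bigcup_iB_{R+2}(y_{i,n})$. By (\ref{test}),
$$\int\Delta\tilde v_n\cdot\Delta\big((1-\zeta_n)w_n\big)\to0 .$$
On the annuli where $\nabla\zeta_n\ne0$, we have $\nabla^2\tilde v_n\to0$ in $L^2$. Also $\Delta g_n\to0$ on the support of $\zeta_n$. Integrating by parts, we get
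$$\int\Delta\tilde v_n\cdot\Delta(\zeta_nw_n)=\int\zeta_n|\Delta\tilde v_n|^2+o(1)=\int\zeta_n|\nabla^2\tilde v_n|^2+o(1)\to\sum_{i=1}^Im_i .$$
Thus $E_{r_n}(v_n)\to\sum_im_i\in\Sigma$. This contradicts (\ref{avoid}) and (\ref{limit}). Hence $E(R_n)\to0$, and the proof is complete. \qed

\end{document}
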